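\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}[thm]{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\K}{\mathbb K}\newcommand{\Ball}{\mathbb B}
\newcommand{\g}{\mathfrak g}\newcommand{\tg}{\mathfrak t}
\newcommand{\Kk}{\mathcal K}\newcommand{\Ll}{\mathcal L}\newcommand{\Nn}{\mathcal N}
\newcommand{\Gg}{\mathcal G}\newcommand{\Bb}{\mathcal B}
\newcommand{\qi}{\mathbf i}\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}\newcommand{\qd}{\mathbf d}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Ad}{Ad}
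\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\cl}{Cl}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\lc}{lc}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1. #2}}

\begin{document}
\title{On word images of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact simply connected simple Lie group. We prove that \emph{the closure of a connected open neighborhood of the identity of $G$ is the image of a word map if and only if it is invariant under $\Aut(G)$ and semialgebraic over $\Q$}. If the Weyl group of $G$ contains $-1$, the image of every non-trivial word is of this kind. For these groups we thus obtain the complete list of word images, a counterpart of Lubotzky's theorem on finite simple groups. As consequences: (1) the minimal traces of the non-trivial words on $\SU(2)$ are exactly the algebraic numbers in $[-2,2)$; and (2) a small operator norm ball about the identity of $\SU(n)$ is a word image exactly when its radius is algebraic.
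\end{abstract}

\maketitle

\section{Introduction}

The study of word equations in compact Lie groups goes back at least to Got\^o \cite{go}, who showed that each element of a compact connected semisimple group is a commutator. Later Borel \cite{bo} proved that every non-trivial word is dominant on every connected semisimple algebraic group. A \emph{word} is an element $w$ of a free group $F_d$ of finite rank. On a group $G$ it induces by substitution the \emph{word map} $w:G^d\to G$. We denote its image by $w(G)$ and call it a \emph{word image}.

Most of the literature fixes the word and lets the group grow. Here we fix the group.

\begin{prob}\label{prob}
Given a simple group $G$, to determine which subsets of $G$ are word images.
\end{prob}

For finite simple groups this was asked by Kassabov, Nikolov and Shalev (see \cite{kkp,lu}). Lubotzky \cite{lu} proved that the word images are the subsets that contain $1$ and are invariant under $\Aut(G)$.

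We study Problem \ref{prob} for compact connected Lie groups with simple Lie algebra. The survey \cite{gkp} describes two kinds of results for these groups.
\begin{itemize}
\item Word images are often large. Many words are surjective on infinitely many groups $\SU(n)$ \cite{et}, and $w(G)^2=G$ when $w\neq1$ and the rank of $G$ is large in terms of $w$ \cite{hls}.
\item Word images can be small. Thom \cite{th} found non-trivial words, now called \emph{almost laws}, whose images lie in any given neighborhood of $1$. Recent work provides shorter almost laws \cite{ye} and almost laws of the form $u^{-1}v$ with $u,v$ positive \cite{ch}.
\end{itemize}
Some individual images have been computed. For instance, Arnous found a word whose minimal trace on $\SU(2)$ is $47/64$, see \cite[\S1]{ch}. To our knowledge, the list of word images was not known for any compact simple Lie group, not even for $\SU(2)$.

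As there are only countably many words, the answer must contain an arithmetic condition. A set is \emph{$\Q$-semialgebraic} if it is a finite Boolean combination of sets $\{P>0\}$, where the polynomials $P$ have rational coefficients. For subsets of $G$ this refers to the matrix entries, see \S\ref{ssnash}.

\subsection{Main results}
Throughout the article \emph{$G$ is a compact, connected, simply connected Lie group with simple Lie algebra}. The word images of a quotient of $G$ are the projections of those of $G$, so simple connectedness is not a restriction.

\begin{mthm}[Characterization of word images]\label{main}
For a subset $S\subset G$ consider the following assertions:
\begin{itemize}
\item[(i)] $S=w(G)$ for some non-trivial word $w$.
\item[(ii)] $S$ is $\Aut(G)$-invariant, it is $\Q$-semialgebraic, and it is the closure of a connected open neighborhood of $1$.
\end{itemize}
Then {\rm(ii)} implies {\rm(i)}. If the Weyl group of $G$ contains $-1$, the two assertions are equivalent.
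\end{mthm}

This solves Problem \ref{prob} in types $A_1$, $B_n$, $C_n$, $D_{2n}$, $G_2$, $F_4$, $E_7$ and $E_8$. The first two conditions of (ii) are necessary in every type. Hence in types $A_n$ ($n\geq2$), $D_{2n+1}$ and $E_6$ the theorem decides which closures of connected open neighborhoods of $1$ are word images. We do not know whether non-trivial words have other images in these three cases. The number of letters of our words depends on $S$, whereas two letters suffice in \cite{lu}.

The first half of the proof of (ii) $\Longrightarrow$ (i) is the following result. It allows us to restrict a word map to any connected neighborhood of the trivial tuple.

\begin{thm}\label{local}
Let $O\subset G^D$ be a connected open neighborhood of $(1,\ldots,1)$ and let $\Kk\subset O$ be compact. There is a map $u:G^{D+1}\to G^D$ whose components are word maps and such that
$$
\Kk\subset u(G^{D+1})\subset\bigcup_{\alpha\in\Aut(G)}\alpha(O).
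$$
\end{thm}

Theorem \ref{local} is proved by approximation, and approximation cannot place the boundary of an image exactly. The second half of the proof deals with the boundary. We parameterize $S$ by a piece of the representation variety of a finitely presented group. Then we construct a word that maps this piece onto $S$ and maps all nearby tuples into $S$.

\subsection{Two consequences}
In rank one the list of word images is explicit.

\begin{cor}\label{su2}
The images of the non-trivial words on $\SU(2)$ are exactly the sets $\{g:\tr g\geq a\}$, where $a\in[-2,2)$ is an algebraic number.
\end{cor}

The second consequence is an exact form of Thom's theorem. Here $\|\cdot\|$ is the operator norm.

\begin{cor}\label{sun}
Let $n\geq2$ and $0<a<2\sin(\pi/n)$. The ball $\{g\in\SU(n):\|g-1\|\leq a\}$ is a word image if and only if $a$ is algebraic.
\end{cor}

\subsection{Structure of the article}
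Section \ref{s2} fixes notation and collects the results that we quote. Section \ref{s3} proves (i) $\Longrightarrow$ (ii) and is independent of the later sections. Theorem \ref{local} is proved in Section \ref{s4}. In Section \ref{s5} we cut out Nash families of tuples by word equations, and in Section \ref{s6} we use them to realize $S$ locally. Section \ref{s7} completes the proof of Theorem \ref{main}, and Section \ref{s8} deduces the two corollaries.

\section{Preliminaries on compact groups and Nash maps}\label{s2}

\subsection{Compact groups}
Let $\g$ be the Lie algebra of $G$, let $N:=\dim\g$ and let $Z$ be the center of $G$. The Killing form gives a Euclidean norm on $\g$ and a bi-invariant distance on $G$, both invariant under $\Aut(G)$. We write $|g|:=\dist(g,1)$ and $[g,h]:=ghg^{-1}h^{-1}$. The closed ball of center $g$ and radius $\delta$ is $\Ball(g,\delta)$. On $G^d$ products and exponentials are taken coordinatewise, and conjugation is simultaneous. For small $X,Y,Y_i\in\g$ and all $g,h\in G$ we have, with constants that depend only on $G$,
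\begin{equation}\label{bch}
\begin{gathered}
\textstyle\log(\exp Y_1\cdots\exp Y_l)=\sum_iY_i+O\big((\sum_i|Y_i|)^2\big)\quad\text{if $\sum_i|Y_i|$ is small},\\
\log[\exp X,\exp Y]=[X,Y]+O\big((|X|+|Y|)^3\big),\qquad |[g,h]|=O(|g||h|).
\end{gathered}
\end{equation}

The adjoint representation is absolutely irreducible, so $\Ad(H)$ spans $\End(\g)$ for each dense subgroup $H\subset G$. It also follows that
\begin{equation}\label{fix}
\text{each $g\notin Z$ has $N$ conjugates under $H$ with no common non-zero fixed vector in $\g$.}
\end{equation}
We will use the following four theorems.
\begin{itemize}
\item \cite{bo} A non-trivial word map is dominant on the complexification $G_\C$. Hence it is a submersion on a dense open subset of $G^d$.
\item \cite{th} For each $\delta>0$ there is a non-trivial $w\in F_2$ such that $|w|<\delta$ on $G^2$.
\item \cite{t2} Each dense subgroup of $G$ contains a free group of rank two.
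\item \cite{fi} The pairs that generate a dense subgroup form a non-empty open subset of $G^2$.
\end{itemize}

\subsection{Nash maps over $\Q$}\label{ssnash}
Let $\K$ be the field of real algebraic numbers. Its elements are definable over $\Q$, so allowing coefficients in $\K$ does not enlarge the class of $\Q$-semialgebraic sets. Using a Chevalley basis, we realize $G$ as an algebraic group of real matrices defined over $\K$, in such a way that a maximal torus $T$ and the root embeddings $\iota_\beta:\SU(2)\to G$ are defined over $\K$. For $\SU(n)$ one may use the real and imaginary parts of the entries. The subgroup $G(\K)$ is dense in $G$.

A \emph{$\Q$-Nash map} is an analytic map on an open set whose graph is $\Q$-semialgebraic. These maps are stable under composition, differentiation and local inversion, see \cite{bcr}. A \emph{block} $B\subset\R^n$ is a finite disjoint union of closed boxes, possibly degenerate, with rational vertices. We denote by $\Nn(B)$ the ring of germs along $B$ of $\Q$-Nash functions on $\R^n$. We denote by $\Gamma(B)$ the group of such germs with values in $G$.

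\begin{lem}\label{am}
Each finite list in $\Nn(B)$ can be extended to a list $f=(f_1,\ldots,f_q)$ with the following property. There are finitely many $Q_j\in\Z[t_1,\ldots,t_n,y_1,\ldots,y_q]$ such that $Q_j(t,f(t))=0$ in $\Nn(B)$ and the matrix $(\partial Q_j/\partial y_i)$ has rank $q$ at $(t,f(t))$ for each $t\in B$.
\end{lem}
\begin{proof}
Suppose first that $B$ is a box, and allow coefficients in $\K$. Apply the Artin--Mazur theorem \cite[Thm.~8.4.4]{bcr} over the real closed field $\K$ and transfer it to $\R$. After adding further functions, the graph of $f$ becomes an open subset of a non-singular $n$-dimensional algebraic set defined over $\K$. Generators of its ideal have the required property, because no vertical vector is tangent to a graph.

If there are several boxes, do this on each of them and extend the new functions by zero. For each box add its indicator function $e$. Use the equations $e^2-e$, $eQ$ and $(1-e)h$, where $Q$ and $h$ run over the equations and the new functions of that box. Finally, treat each coefficient in $\K$ as a new constant function and add its minimal polynomial to the equations.
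\end{proof}

\begin{lem}\label{gen}
{\rm(a)} Each $\gamma\in\Gamma(B)$ is a product of elements of $\Gamma(B)$ with values in a prescribed neighborhood of $1$.

{\rm(b)} Each $\Q$-Nash germ $A$ along $B$ with values in $\End(\g)$ is a finite sum $\sum_jn_j\Ad\gamma_j$, where $n_j\in\Z$ and $\gamma_j\in\Gamma(B)$.
\end{lem}
\begin{proof}
(a) We may work on one box at a time. Let $t_0$ be its center and put $\gamma_j(t):=\gamma(t_0+\frac jL(t-t_0))$ for $0\leq j\leq L$. If $L$ is large, the germs $\gamma_{j+1}\gamma_j^{-1}$ are close to $1$. The constant $\gamma_0$ belongs to the dense group $G(\K)$, which is generated by its elements close to $1$.

(b) The operators $\ad(X)\Ad(g)$ span a non-zero two-sided ideal of $\End(\g)$, so they span $\End(\g)$. Hence there are $g_1,\ldots,g_L\in G(\K)$ such that the map $G^L\to\End(\g)$, $h\mapsto\sum_j(\Ad h_j-\Ad g_j)$ is a submersion at $(g_j)_j$. It has a $\Q$-Nash section near $0$. Compose this section with $A/k$ for a large integer $k$, and multiply the resulting identity by $k$.
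\end{proof}

\subsection{A parameterization with an inward direction}
The next lemma combines normal crossings with the fold $t\mapsto t^2$. These two devices, together with the stability of surjectivity under approximation that we use in Section \ref{s4}, serve in \cite{fe} to construct Nash maps with prescribed image.

\begin{lem}\label{param}
Let $S\subset G$ be a non-empty $\Q$-semialgebraic set with $S=\cl(\Int S)$. There are a block $B\subset\R^N$, a germ $\varphi\in\Gamma(B\times\{0\})$, an integer $m\geq2$ and $c>0$ such that $\varphi(B\times\{0\})=S$ and
$$
\Ball(\varphi(t,\tau),c\tau^m)\subset S\quad\text{for all $t$ near $B$ and all small $\tau\geq0$.}
$$
\end{lem}
\begin{proof}
Choose a polynomial $f$ over $\K$ that vanishes on the boundary of $S$ but not on all of $G$. By Hironaka's theorem \cite{hi} there are a compact non-singular real algebraic set $G'$ and a regular map $\pi:G'\to G$, both defined over $\K$, such that $\pi$ is a diffeomorphism over $\{f\neq0\}$ and $f\circ\pi$ has only normal crossings. Thus $G'$ is covered by finitely many sets $\psi(P)$ of the following kind. The map $\psi$ is a $\Q$-Nash chart on an open box $P'$, on which $f\circ\pi\circ\psi$ is a unit times $y_1^{m_1}\cdots y_e^{m_e}$, with $e\geq0$ and $m_i\geq1$. The set $P\subset P'$ is a closed box with rational vertices whose first $e$ sides equal $[-b^2,b^2]$ for a rational $b>0$.

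Given signs $\epsilon_1,\ldots,\epsilon_e$, the map $\pi\circ\psi$ sends the orthant $P'\cap\{\epsilon_1y_1>0,\ldots,\epsilon_ey_e>0\}$ either into $S$ or into its complement. Call the orthant \emph{good} in the first case. As $S\setminus\{f=0\}$ is dense in $S$, the set $S$ is the union of the images of the closures in $P$ of the good orthants. For a good orthant put
$$
\varphi(t,\tau):=(\pi\circ\psi)\big(\epsilon_1(t_1^2+\tau),\ldots,\epsilon_e(t_e^2+\tau),t_{e+1},\ldots,t_N\big).
$$
Here $t$ is near the box obtained from $P$ by replacing its first $e$ sides with $[-b,b]$. Translate these boxes by rational vectors to make them disjoint, and let $B$ be their union. Then $\varphi(B\times\{0\})=S$.

For $t$ near $B$ and small $\tau\geq0$ we have $\varphi(t,\tau)\in S$ and $|f(\varphi(t,\tau))|\geq c'\tau^m$, provided that $m$ exceeds all the sums $\sum_i m_i$. As $f$ is Lipschitz on $G$, there is $c>0$ such that for $\tau>0$ the connected set $\Ball(\varphi(t,\tau),c\tau^m)$ misses $\{f=0\}$. It is therefore contained in $S$.
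\end{proof}

\section{The shape of a word image}\label{s3}

In this section $w\in F_d$ is non-trivial, $S:=w(G)$ and $r$ is the rank of $G$.

\begin{lem}\label{easy}
The set $S$ is $\Aut(G)$-invariant and $\Q$-semialgebraic, and $S=\cl(\Int S)$. If the Weyl group contains $-1$, then $1\in\Int S$.
\end{lem}
\begin{proof}
Word maps commute with automorphisms, and $S$ is $\Q$-semialgebraic by the Tarski--Seidenberg theorem. The compact set $S$ is the closure of its interior by Borel's theorem.

If the Weyl group contains $-1$, there are $r$ pairwise strongly orthogonal roots. Indeed, a long root $\theta$ is strongly orthogonal to the roots in $\theta^\perp$. The Weyl group of these roots is the stabilizer of $\theta$, so it contains $-s_\theta$, and we continue with each irreducible component. We obtain a homomorphism $\SU(2)^r\to G$ that maps a maximal torus onto $T$. The set $w(\SU(2))$ is connected and invariant under conjugation, and it contains $1$ and some other point. Hence it is a neighborhood of $1$. It follows that $S\cap T$ is a neighborhood of $1$ in $T$, and so $S$ is a neighborhood of $1$ in $G$.
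\end{proof}

Let $\omega_1,\ldots,\omega_r$ be the fundamental weights and let $\chi=(\chi_1,\ldots,\chi_r):G_\C\to\C^r$ be given by the corresponding characters.

\begin{lem}\label{divisor}
Assume that the Weyl group contains $-1$ and put $f:=\chi\circ w:G_\C^d\to\C^r$. If $Y\subset\C^r$ is an algebraic set of codimension at least $2$, then $f^{-1}(Y)$ contains no hypersurface.
\end{lem}
\begin{proof}
The coordinate ring of a simply connected semisimple group is factorial and its units are constant \cite{kklv}. Order the weight lattice by a linear form that is injective on it and positive on the positive roots. For a non-zero $h\in\C[G_\C^d]$ write
$$
h(a_1sb_1^{-1},\ldots,a_dsb_d^{-1})=\sum_\mu h_\mu(a,b)\,\mu(s),\qquad a,b\in G_\C^d,\ s\in T_\C.
$$
Let $\nu(h)$ be the largest weight that occurs, and let $\lc(h)\in\C[G_\C^{2d}]$ be its coefficient. The map $\lc$ is multiplicative. Fix $n\in G$ with $nsn^{-1}=s^{-1}$ for all $s\in T_\C$.

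\step{1}{If $\lc(h)$ is constant, then $h$ is constant.} Multiplying all the $a_j$ on the right by $s'\in T_\C$ multiplies $h_\mu$ by $\mu(s')$, so $\nu(h)=0$. Multiplying all the $a_j$ and $b_j$ on the right by $n$ inverts $s$, so the set of weights that occur is symmetric. Hence only the weight $0$ occurs, and $h$ is constant.

\step{2}{The functions $\lc(f_1),\ldots,\lc(f_r)$ are pairwise coprime.} We may assume that $w$ is cyclically reduced, of length $\ell$. Its $k$-th letter becomes $p_ksq_k^{-1}$, where $(p_k,q_k)$ is $(a_j,b_j)$ for the letter $x_j$ and $(b_jn,a_jn)$ for the letter $x_j^{-1}$. So $w$ becomes conjugate to $sg_1\cdots sg_\ell$, where $g_k:=q_k^{-1}p_{k+1}$ and indices are taken modulo $\ell$. As $w$ is cyclically reduced, $q_k$ and $p_{k+1}$ involve two different variables among the $a_j,b_j$.

Let $\Delta_i$ be the diagonal matrix coefficient of the highest weight vector in the $i$-th fundamental representation. Expanding the trace in a basis of weight vectors gives
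$$
\nu(f_i)=\ell\omega_i,\qquad\lc(f_i)=\Delta_i(g_1)\cdots\Delta_i(g_\ell).
$$
The function $\Delta_i$ is irreducible. Indeed, its non-constant factors are eigenvectors for a pair of opposite Borel subgroups, so they have non-zero dominant weights, and these weights add up to $\omega_i$. Hence each $\Delta_i(g_k)$ is irreducible. Under right translation of a single variable by $T_\C$, it has weight $\pm\omega_i$ if the variable occurs in $g_k$, and weight $0$ otherwise. Thus $\Delta_i(g_k)$ and $\Delta_j(g_{k'})$ are not proportional if $i\neq j$.

\step{3}{Conclusion.} Suppose that $\{h=0\}\subset f^{-1}(Y)$ with $h$ irreducible. For each $i$ there is a non-zero polynomial $P_i$ that vanishes on $Y$ and does not involve the $i$-th coordinate. Then $\lc(h)$ divides $\lc(P_i\circ f)$. Different monomials in $f_1,\ldots,f_r$ have different largest weights, so $\lc(P_i\circ f)$ is a constant times a monomial in the $\lc(f_j)$ with $j\neq i$. As this holds for each $i$, Step 2 shows that $\lc(h)$ is constant. This contradicts Step 1.
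\end{proof}

\begin{prop}\label{conn}
If the Weyl group contains $-1$, then $\Int S$ is connected.
\end{prop}
\begin{proof}
Suppose that $\Int S=U_1\sqcup U_2$ with $U_1,U_2$ open and non-empty. Both sets are semialgebraic and invariant under conjugation. The set $E:=\cl(U_1)\cap\cl(U_2)$ does not meet $\Int S$.

The map $\chi$ is real on $G$. It identifies the space of conjugacy classes, which is a closed $r$-simplex, with $\chi(G)\subset\R^r$. Triangulate $\chi(G)$ compatibly with the disjoint open subsets $\chi(U_1)$ and $\chi(U_2)$. Their closures are unions of closed $r$-simplices, and no $r$-simplex lies in both. If an $(r-1)$-simplex lay in both closures, it would be a face of exactly two $r$-simplices, both contained in $\chi(S)$. Then $E$ would meet $\Int S$. Therefore $\dim\chi(E)\leq r-2$.

The complement of $w^{-1}(E)$ in $G^d$ is the disjoint union of the non-empty open sets $w^{-1}(G\setminus\cl(U_i))$, $i=1,2$. So the semialgebraic set $w^{-1}(E)$ has codimension at most $1$, and its Zariski closure in $G_\C^d$ contains a hypersurface. This contradicts Lemma \ref{divisor} applied to the Zariski closure of $\chi(E)$.
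\end{proof}

\section{Restricting the domain of a word map}\label{s4}

In this section we prove Theorem \ref{local}. As in \cite{lu}, we prescribe values on generating tuples and keep the word trivial on the other tuples, here up to a small error.

Let $d\geq2$. The compact group $\Gg:=\Aut(G)\ltimes Z^d$ acts on $G^d$ by $x\mapsto(\alpha(x_i)\zeta_i)_i$. It acts on $G$ and $\g$ through $\Aut(G)$. Let $\Omega\subset G^d$ be the set of tuples whose first two entries generate a dense subgroup. It is non-empty, open and $\Gg$-invariant, and $\Gg$ acts freely on it.

Let $\Ll$ be the set of continuous $\Gg$-equivariant maps $X:G^d\to\g$ such that $\exp(sX)$ is a uniform limit of word maps for each $s\in\R$. By the Lie product formula $\Ll$ is a real vector space, and it is closed under uniform limits. Each element $\sum_wn_ww$ of the group ring $\R[F_d]$ defines a map $G^d\to\End(\g)$, $x\mapsto\sum_wn_w\Ad w(x)$. Let $\Bb$ be the uniform closure of the algebra of these maps. It is stable under transposition and under the continuous functional calculus of symmetric elements. Since $w\exp(X)w^{-1}=\exp(\Ad(w)X)$, the space $\Ll$ is a $\Bb$-module.

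The next lemma halves logarithms by means of integer combinations of conjugations. Chen \cite[Prop.~6.1]{ch} uses this idea on compact sets of irreducible pairs of unitary matrices. We need convergence on all of $G^d$.

\begin{lem}\label{oneparam}
For each $x\in\Omega$ we have $\{X(x):X\in\Ll\}=\g$.
\end{lem}
\begin{proof}
By irreducibility it suffices to find $X\in\Ll$ with $X(x)\neq0$. Choose two words whose values at $x$ generate a free group of rank two, and substitute them in an almost law. This gives, for each $\delta>0$, a word $y$ with $y(x)\neq1$ and $|y|<\delta$ on $G^d$. For small $\delta$ the exponent sums of $y$ vanish, so $y$ is $\Gg$-equivariant.

Take such a word with $\delta$ small. By \eqref{fix} it has conjugates $z_1,\ldots,z_N\in F_d$ whose values at $x$ have no common non-zero fixed vector. Put
$$
H:=1-2\sum_{j=1}^N(1-z_j^{-1})(1-z_j)\in\Z[F_d].
$$
As an element of $\Bb$ it is symmetric, with $0\leq H\leq\id$ on $G^d$ and $\theta:=\|H(x)\|<1$. Let $L\geq1$ be the $\ell^1$-norm of $H$ in $\Z[F_d]$ and put $k_n:=\lfloor\sqrt n\rfloor+1$. The element $\frac12(1-H^{k_n})=\sum_wa_{n,w}w$ has integer coefficients and $\ell^1$-norm at most $L^{k_n}$.

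Now let $y_0$ be a word as above, for a new $\delta$ to be fixed. Define
$$
y_{n+1}:=\prod_w(wy_nw^{-1})^{a_{n,w}},\qquad X_n:=2^n\log y_n,
$$
where the product is taken in any order. As long as $L^{k_n}|y_n|$ is small, \eqref{bch} gives
\begin{equation}\label{rec}
X_{n+1}=(\id-H^{k_n})X_n+E_n,\qquad|E_n|\leq\eta_n|X_n|^2,\qquad\eta_n:=CL^{2k_n}2^{-n}.
\end{equation}
The series $\sum_n\eta_n$ converges. Hence for small $\delta$ induction shows that \eqref{rec} holds for all $n$, with $|X_n|\leq\delta+4\delta^2\sum_j\eta_j\leq2\delta$ on $G^d$.

Put $\Pi_{j,n}:=\prod_{j\leq i<n}(\id-H^{k_i})$, so that $X_n=\Pi_{0,n}X_0+\sum_{j<n}\Pi_{j+1,n}E_j$. For fixed $j$ the functions $\prod_{j\leq i<n}(1-t^{k_i})$ converge uniformly on $[0,1]$. Indeed, they do so on compact subsets of $[0,1)$, and they lie between $0$ and $1-t^{k_j}$. Thus the $\Pi_{j,n}$ converge uniformly on $G^d$ as $n\to\infty$, and they have norm at most $1$. As $\sum_j\sup|E_j|<\infty$, the $X_n$ converge uniformly to an equivariant map $X$. The words $y_n^{\lfloor2^ns\rfloor}$ converge uniformly to $\exp(sX)$, so $X\in\Ll$.

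Finally, $|X_{n+1}(x)|\geq(1-\theta^{k_n}-2\delta\eta_n)|X_n(x)|$. For small $\delta$ all these factors are positive, and $\sum_n(\theta^{k_n}+2\delta\eta_n)<\infty$. Therefore $X(x)\neq0$.
\end{proof}

\begin{lem}\label{approx}
Each continuous $\Gg$-equivariant map $X:G^d\to\g$ with compact support in $\Omega$ belongs to $\Ll$.
\end{lem}
\begin{proof}
We first claim: \emph{if $x\in\Omega$ and $y\in G^d\setminus\Gg x$, there is $b\in\Bb$ with $b(x)=\id$ and $b(y)=0$}. The elements of $\R[F_d]$ that vanish at $y$ take values at $x$ in a two-sided ideal of $\End(\g)$, and we must show that this ideal is not zero. If it were, the simple $F_d$-module $\g$ defined by $x$ would occur in the semisimple module defined by $y$. The two would then be isomorphic, as they have the same dimension. By density an isomorphism normalizes $\Ad(G)=G/Z$. The induced automorphism lifts to some $\alpha\in\Aut(G)$ with $y_i\in\alpha(x_i)Z$ for all $i$, which is a contradiction.

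Replacing $b$ with a suitable function of $b^*b$, we may assume that $b$ vanishes near $y$.

Fix $\veps>0$. For $x\in\Omega$ choose $X_x\in\Ll$ with $X_x(x)=X(x)$. The open set $O_x:=\{|X-X_x|<\veps\}$ contains $\Gg x$. By compactness a finite product $e$ of elements $b$ as above vanishes outside $O_x$ and satisfies $e(x)=\id$. Then $e^*e$ is positive definite near $x$.

Covering the support of $X$ and rescaling, we get finitely many $X_i\in\Ll$ and $P_i\in\Bb$ with $P_i\geq0$, such that $|X-X_i|<\veps$ wherever $P_i\neq0$, and $P:=\sum_iP_i\geq\id$ on the support of $X$. Put $M:=\max(P,1)^{-1/2}$ and $E_i:=MP_iM\in\Bb$. Then $E_i\geq0$ and $\sum_iE_i\leq\id$, with equality on the support of $X$. Consequently
$$
\Big|X-\sum_iE_iX_i\Big|=\Big|\sum_iE_i(X-X_i)\Big|\leq\veps\sum_i\tr E_i\leq N\veps.
$$
As $\sum_iE_iX_i\in\Ll$ and $\Ll$ is closed, $X\in\Ll$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
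Put $d:=D+1$ and $q:=DN$, so that $q=\dim G^D=\dim G^d-\dim\Gg$. Write $\Kk$ as a finite union of compact sets $\Kk_i$, each contained in the interior of a closed coordinate ball $V_i\subset O$. Choose pairwise disjoint closed balls $V_i'\subset\R^q\setminus\{0\}$. There is a continuous map $\lambda:\R^q\to O$ that sends $0$ to $(1,\ldots,1)$ and each $V_i'$ homeomorphically onto $V_i$. Indeed, on a thin shell around $V_i'$ we contract $\partial V_i$ to a point and then follow a path in $O$ to $(1,\ldots,1)$, and outside the shells we let $\lambda$ be constant.

Let $\theta:\R^q\to[0,1]$ be continuous, compactly supported and equal to $1$ on each $V_i'$. Put $\lambda_j(y):=\lambda(\frac jL\theta(y)y)$ for $0\leq j\leq L$. If $L$ is large, the maps $\lambda_{j+1}\lambda_j^{-1}$ are uniformly close to $1$, and they equal $1$ outside a compact set. So each component of $\lambda_L$ is a finite product of exponentials of compactly supported continuous maps $\R^q\to\g$.

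By the slice theorem we can embed $\R^q$ in $\Omega$ so that the action identifies $\Gg\times\R^q$ with an open subset of $\Omega$. Extend $\lambda_L$ equivariantly to this subset, and by $1$ to the rest of $G^d$. By Lemma \ref{approx} the extension is a uniform limit of maps $u$ whose components are word maps. Its image is a compact subset of the open set $\bigcup_\alpha\alpha(O)$, so a close enough $u$ takes values in that set. Moreover, $u|_{V_i'}$ is close to a homeomorphism onto $V_i$, so $\Kk_i\subset u(V_i')$ by Brouwer's theorem.
\end{proof}

\section{The main tool: Rigid families}\label{s5}

Fix a block $B\subset\R^n$ and write $\Gamma:=\Gamma(B)$. A \emph{family} is a tuple $\sigma\in\Gamma^D$, and an \emph{extension} of $\sigma$ is a family obtained by adding coordinates. A \emph{relator} of $\sigma$ is a word $r$ such that $r(\sigma)=1$ in $\Gamma$. For $t$ near $B$ its derivative $J_r(t):\g^D\to\g$ is defined by
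$$
\log r(\exp(Y)\sigma(t))=J_r(t)Y+O(|Y|^2).
$$
Here and below, estimates are uniform for $t$ in some neighborhood of $B$. For $(\xi,X)\in\R^n\times\g$ and $\gamma\in\Gamma$ put
$$
c_{\xi,X}(\gamma):=\partial_\xi\gamma(t)\,\gamma(t)^{-1}+X-\Ad\gamma(t)\,X.
$$
The vectors $c_{\xi,X}(\sigma)\in\g^D$ come from moving the parameter and conjugating, so they lie in the kernel of each $J_r(t)$.

\begin{define}
The family $\sigma$ is \emph{rigid} if it has relators $r_1,\ldots,r_l$ such that, for each $t$ near $B$, the map $(\xi,X)\mapsto c_{\xi,X}(\sigma)$ is an isomorphism from $\R^n\times\g$ onto the kernel of $J(t):=(J_{r_1}(t),\ldots,J_{r_l}(t))$.
\end{define}

\subsection{Existence of rigid extensions}
We encode addition and multiplication by von Staudt's constructions, with incidence expressed by group relations. This idea is due to Kapovich and Millson \cite{km}, who used it for the group ${\rm PO}(3)$.

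\begin{prop}\label{rigid}
Each family has a rigid extension.
\end{prop}
\begin{proof}
For a subgroup $\Lambda\subset\Gamma$ and $t\in B$, a \emph{cocycle at $t$} is a map $c:\Lambda\to\g$ such that $c(\gamma\gamma')=c(\gamma)+\Ad\gamma(t)\,c(\gamma')$. Equivalently, $\gamma\mapsto\gamma_\veps:=(1+\veps c(\gamma))\gamma(t)$ is a homomorphism to the group of points of $G$ over the ring $\R[\veps]$, where $\veps^2=0$. We will construct a finitely generated $\Lambda$ that contains the coordinates of the given family and satisfies:
\begin{itemize}
\item[$(*)$] \emph{for each $t\in B$, each cocycle at $t$ equals $c_{\xi,X}$ for a unique pair $(\xi,X)$.}
\end{itemize}
This suffices. Extend the family to a generating tuple $\sigma$ of $\Lambda$. The vectors $c(\sigma)$, where $c$ is a cocycle at $t$, form the common kernel of the $J_r(t)$ for all relators $r$. At a given $t\in B$ finitely many relators cut out this kernel. By semicontinuity of the rank they satisfy the condition of the definition near $t$, and $B$ is compact.

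\step{1}{The constants.} Identify $\SU(2)$ with the unit quaternions, so that $\iota_\beta(e^{\qi\theta})\in T$. The elements $\iota_\beta(\qj)$, for $\beta$ a simple root, generate a finite subgroup of the normalizer of $T$ that maps onto the Weyl group \cite{t1}. Let $T_M$ be the $M$-torsion subgroup of $T$. Choose a multiple $M$ of $8$ so divisible that:
\begin{itemize}
\item the roots restrict to pairwise different non-trivial characters of $T_M$;
\item for each root $\beta$, no root other than $\pm\beta$ is trivial on $T_M\cap\ker\beta$.
\end{itemize}
Let $F$ be the finite group generated by $T_M$ and the $\iota_\beta(\qj)$. Let $\Lambda_0\subset G(\K)$ be generated by $F$ and the elements $v_\beta:=\iota_\beta((\qi+\qj)/\sqrt2)$, for $\beta$ simple.

\emph{The group $\Lambda_0$ acts irreducibly on $\g_\C$.} An invariant subspace is the sum of a subspace of $\tg_\C$ and some root spaces, where $\tg$ is the Lie algebra of $T$. The Weyl group is irreducible on $\tg_\C$ and moves each root to a simple one. Finally, $v_\beta$ exchanges the non-zero vectors $d\iota_\beta(\qi)\in\tg$ and $d\iota_\beta(\qj)\in\g_\beta+\g_{-\beta}$. So a non-zero invariant subspace contains $\tg_\C$, and then all root spaces.

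\step{2}{Cocycles that vanish on $F$.} Let $\Lambda\supset\Lambda_0$ and let $c$ be a cocycle at $t$ with $c|_F=0$. Suppose that $\gamma=\iota_\beta(u)\in\Lambda$, where $\beta$ is simple and $u$ is a germ with values in the pure unit quaternions. We claim: \emph{$\gamma_\veps=\iota_\beta(u_\veps)$ for a pure unit quaternion $u_\veps$ over $\R[\veps]$}.

As $\gamma$ commutes with $T_M\cap\ker\beta$, the vector $c(\gamma)$ is fixed by this group. It thus lies in the direct sum of the image of $d\iota_\beta$ and of $\ker d\beta\subset\tg$. From $\gamma^2=\iota_\beta(-1)\in F$ we get $c(\gamma)+\Ad\gamma(t)\,c(\gamma)=0$. Since $\gamma(t)$ acts trivially on $\ker d\beta$, the second component of $c(\gamma)$ vanishes. Hence $\gamma_\veps=\iota_\beta(u_\veps)$ for a unit quaternion $u_\veps$. It is pure because $u_\veps^2=-1$.

For $u=(\qi+\qj)/\sqrt2$, the relations $u\qi u^{-1}=\qj$ and $u\qj u^{-1}=\qi$ also hold for $u_\veps$, and they force $u_\veps=u$. So \emph{$c$ vanishes on $\Lambda_0$}.

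From now on fix one simple root $\beta$, omit $\iota_\beta$, and regard pure quaternions as vectors of $\R^3$. Two of them are orthogonal if and only if they anticommute. Consequently, \emph{if $u,u'\in\Lambda$ are orthogonal pure germs, then $u_\veps$ and $u'_\veps$ are orthogonal}. Write $u\wedge u':=(u\times u')/|u\times u'|$ when the cross product does not vanish on $B$. It follows that
\begin{equation}\label{wedge}
(u\wedge u')_\veps=u_\veps\wedge u'_\veps\qquad\text{whenever }u,\ u',\ u\wedge u'\in\Lambda.
\end{equation}

\step{3}{Arithmetic.} For $a$ in $\Nn(B)$ or in $\R[\veps]$ put $p(a):=(a\qi+\qk)/\sqrt{1+a^2}$. As $\Lambda_0$ contains $e^{\qi\pi/4}$, it contains $\qi$, $\qj$, $\qk=p(0)$, $p(1)$ and $\qd:=(\qi-\qj)/\sqrt2$. Define
$$
V(a):=p(a)\wedge\qj,\quad H(b):=(V(b)\wedge\qd)\wedge\qi,\quad P(a,b):=((V(1)\wedge H(b))\wedge\qk)\wedge V(a).
$$
These vectors are proportional to $(-1,0,a)$, $(0,1,-b)$ and $(a,ab,1)$. A direct computation gives
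\begin{equation}\label{staudt}
\begin{aligned}
p(a+b)&=\pm((V(a)\wedge H(b))\wedge\qd)\wedge\qj,\\
p(ab)&=\pm(((P(a,b)\wedge\qi)\wedge\qd)\wedge\qj)\wedge\qj.
\end{aligned}
\end{equation}
If the normalizations are omitted, each cross product in these formulas has a coordinate equal to $\pm1$. So they are defined for all $a,b$, and they hold over both rings.

\step{4}{The group $\Lambda$.} The curve $a\mapsto p(a)p(0)^{-1}$ passes through $1$ with non-zero velocity. By Step 1 there are $g_1,\ldots,g_N\in\Lambda_0$ such that
$$
(a_1,\ldots,a_N)\mapsto\prod_{i=1}^Ng_i\,p(a_i)p(0)^{-1}g_i^{-1}
$$
is a $\Q$-Nash chart of $G$ at $1$. By Lemma \ref{gen}(a) the coordinates of the given family lie in the group generated by $\Lambda_0$ and finitely many $p(f_i)$ with $f_i\in\Nn(B)$. Enlarge the list $f=(f_i)_i$ and choose polynomials $Q_j$ as in Lemma \ref{am}. Write $Q_j=Q_j^+-Q_j^-$, where the $Q_j^\pm$ have non-negative integer coefficients. Starting with $p(0)$, $p(1)$, the $p(t_i)$ and the $p(f_i)$, compute each $p(Q_j^\pm(t,f))$ by repeated use of \eqref{staudt}. Let $\Lambda$ be generated by $\Lambda_0$, the $p(t_i)$, the $p(f_i)$, and all the vectors that appear in these computations.

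\step{5}{Proof of $(*)$.} Let $c$ be a cocycle at $t\in B$. As $F$ is finite, after subtracting some $c_{0,X}$ we may assume that $c|_F=0$. Each $p(a)$ is orthogonal to $\qj$. So by Step 2 there are real vectors $\xi$ and $\eta$ with
$$
p(t_i)_\veps=p(t_i+\veps\xi_i),\qquad p(f_i)_\veps=p(f_i(t)+\veps\eta_i).
$$
By \eqref{wedge} and \eqref{staudt} we have $p(Q_j^\pm(t,f))_\veps=p(Q_j^\pm(t+\veps\xi,f(t)+\veps\eta))$. The germs $p(Q_j^+(t,f))$ and $p(Q_j^-(t,f))$ are equal, so $Q_j(t+\veps\xi,f(t)+\veps\eta)=0$ for all $j$. The rank condition of Lemma \ref{am} gives $\eta=\partial_\xi f(t)$. Thus $c$ and $c_{\xi,0}$ agree on $\Lambda_0$, on the $p(t_i)$ and on the $p(f_i)$. By \eqref{wedge} they agree on all the generators of $\Lambda$.

For uniqueness, suppose that $c_{\xi,X}=0$. Then $X$ is fixed by $\Lambda_0$, so $X=0$. Evaluating at the $p(t_i)$ gives $\xi=0$.
\end{proof}

\subsection{Newton's method with words}
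Let $A=\sum_jn_j\Ad\gamma_j$ be as in Lemma \ref{gen}(b). We say that a family $\sigma$ \emph{carries $A$} if the $\gamma_j$ are among its coordinates. Denote the corresponding letters by $x_j$ and put $L_A(x,y):=\prod_j(x_jyx_j^{-1})^{n_j}$. By \eqref{bch}, for $y$ near $1$,
\begin{equation}\label{linear}
\log L_A(x,y)=A(t)\log y+O\big(|y|^2+|y|\dist(x,\sigma(t))\big).
\end{equation}

\begin{prop}\label{newton}
Let $\sigma$ be a family and let $q\geq2$. There are a family $\sigma'$, a tuple of words $R$ with $R(\sigma')=\sigma$, and a constant $C$ with the following property. If $t$ is near $B$ and $\delta:=\dist(x,\sigma'(t))$ is small, there are $s\in\R^n$ and $g\in G$ such that
$$
|s-t|+|g|\leq C\delta\quad\text{and}\quad\dist(R(x),g\sigma(s)g^{-1})\leq C\delta^q.
$$
\end{prop}
\begin{proof}
Let first $q=2$. By Proposition \ref{rigid} we may assume that $\sigma$ is rigid, since the added components of $R$ can be discarded at the end. Let $\Pi(t)$ be the orthogonal projection onto $\ker J(t)$. It is $\Q$-Nash, because this kernel has a $\Q$-Nash basis. Hence $A:=-(J^*J+\Pi)^{-1}J^*$ is $\Q$-Nash too, and $\id+AJ=\Pi$. Let $\sigma'$ be an extension of $\sigma$ that carries all the entries $A_{ij}\in\End(\g)$ of $A$, and put
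$$
R_i(x):=\Big(\prod_{j=1}^lL_{A_{ij}}(x,r_j(x))\Big)x_i.
$$
Then $R(\sigma')=\sigma$. Write the coordinates of $x$ that correspond to $\sigma$ as $\exp(Y)\sigma(t)$, with $|Y|\leq\delta$. By \eqref{bch} and \eqref{linear},
$$
R(x)=\exp\big(\Pi(t)Y+O(\delta^2)\big)\sigma(t).
$$
By rigidity $\Pi(t)Y=c_{\xi,X}(\sigma)$ with $|\xi|+|X|=O(\delta)$. The tuple $\exp(X)\sigma(t+\xi)\exp(-X)$ has the same expansion, so we take $s:=t+\xi$ and $g:=\exp X$.

Suppose now that $(\sigma',R)$ works for $q$. Apply the case $q=2$ to $\sigma'$ to obtain $(\sigma'',R')$. As word maps commute with conjugation, $(\sigma'',R\circ R')$ works for $2q$.
\end{proof}

\section{Building boundaries with words}\label{s6}

We now realize $S$ as the image of a word map restricted to a small open set. The letter $z$ in the statement leaves room for a correction that will be made in Section \ref{s7}.

\begin{prop}\label{fold}
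Let $S\subset G$ be a non-empty $\Q$-semialgebraic set, invariant under conjugation, with $S=\cl(\Int S)$. There are a word $W(x,z)$, where $x\in G^D$ and $z\in G$, a compact set $\Kk\subset G^D$ with finitely many connected components, and an integer $\mu\geq1$ such that:
\begin{itemize}
\item[(a)] $W(\Kk\times\{1\})=S$;
\item[(b)] $\Ball(W(x,z),|z|^\mu)\subset S$ for all $(x,z)$ in a neighborhood of $\Kk\times\{1\}$.
\end{itemize}
\end{prop}
\begin{proof}
Let $B$, $\varphi$, $m$ and $c$ be given by Lemma \ref{param}. The word $W$ will be a composition $v\circ u$. The word $v$ maps a family of cones into $S$, and $u$ folds a whole neighborhood into the conjugates of these cones.

\step{1}{The cones.} Apply Proposition \ref{newton} to the block $B\times\{0\}$, the family $(\varphi)$ and $q=m$. We get a family $\sigma(t,\tau)$ and a word $v$ with $v(\sigma)=\varphi$. We claim: \emph{there are $\epsilon,c_1>0$ such that, for $t$ near $B$ and small $\tau\geq0$,}
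\begin{equation}\label{cone}
\dist(y,\sigma(t,\tau))\leq\epsilon\tau\quad\Longrightarrow\quad\Ball(v(y),c_1\tau^m)\subset S.
\end{equation}
Indeed, $v(y)$ is within $C\epsilon^m\tau^m$ of a conjugate of $\varphi(t',\tau')$, where $(t',\tau')$ is within $C\epsilon\tau$ of $(t,\tau)$. Put $c_1:=2^{-m-1}c$ and choose $\epsilon$ with $C\epsilon\leq\frac12$ and $C\epsilon^m\leq c_1$. Then $\tau'\geq\tau/2$, so the ball of radius $2c_1\tau^m$ about that conjugate lies in $S$. The claim follows.

\step{2}{Words that compute a squared norm.} Let $V(t)$ be the direction of the axis of the cone, that is, $V_i(t):=\partial_\tau\sigma_i(t,0)\,\sigma_i(t,0)^{-1}$. Take an orthonormal basis $e_1,\ldots,e_N$ of $\g$, defined over $\K$, with $E:=[e_1,e_2]\neq0$. Consider the operators
$$
P_aY:=\langle Y,e_a\rangle e_1,\qquad P_a'Y:=\langle Y,e_a\rangle e_2,\qquad A_i(t)Y:=\frac{\langle Y,E\rangle}{|E|^2}V_i(t).
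$$
They satisfy $A_i(t)\sum_a[P_aY,P_a'Y]=|Y|^2V_i(t)$.

Apply Proposition \ref{newton} to the block $B$, the family $\sigma(\cdot,0)$ and $q=2$. We get a family $\sigma'$, a tuple of words $R$ and a constant $C_0$. By Proposition \ref{rigid} there is a rigid extension $\widetilde\sigma\in\Gamma(B)^{D+1}$ of $\sigma'$ that carries all the $P_a$, $P_a'$ and $A_i$, and whose last coordinate is the constant $1$. Let $r_1,\ldots,r_l$ and $J$ be as in the definition of rigidity for $\widetilde\sigma$. Write $\widetilde x=(x,z)\in G^D\times G$ and put
$$
q_i(\widetilde x,y):=L_{A_i}\Big(\widetilde x,\prod_{a=1}^N\big[L_{P_a}(\widetilde x,y),L_{P_a'}(\widetilde x,y)\big]\Big).
$$
If both $\dist(\widetilde x,\widetilde\sigma(t))$ and $|y|$ are $O(\rho)$, then \eqref{bch} and \eqref{linear} give
\begin{equation}\label{square}
\log q_i(\widetilde x,y)=|\log y|^2V_i(t)+O(\rho^3).
\end{equation}

\step{3}{The fold.} For a positive integer $k$ define
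$$
u_i(\widetilde x):=\Big(\prod_{j=1}^lq_i(\widetilde x,r_j(\widetilde x))\Big)^kR_i(\widetilde x),\qquad W:=v\circ u.
$$
Define $\Kk$ by $\Kk\times\{1\}=\widetilde\sigma(B)$. As $W(\widetilde\sigma(t))=v(\sigma(t,0))=\varphi(t,0)$, assertion (a) holds.

The space $\ker J(t)$ consists of the vectors $c_{\xi,X}(\widetilde\sigma)$. So by the inverse function theorem each point close to $\widetilde\sigma(B)$ is conjugate to a point
$$
\widetilde x=\exp(Y)\widetilde\sigma(t),\qquad\text{with $t$ near $B$, $Y\perp\ker J(t)$ and $\rho:=|Y|$ small.}
$$
It is enough to prove (b) for these points. Put $Q:=|J(t)Y|^2$. As $J$ has constant rank, $c_2\rho^2\leq Q\leq c_3\rho^2$ for some constants $c_2,c_3>0$. We have $\sum_j|\log r_j(\widetilde x)|^2=Q+O(\rho^3)$, so \eqref{square} gives
$$
u(\widetilde x)=\exp\big(kQV(t)+O_k(\rho^3)\big)R(\widetilde x).
$$
The subscript indicates that the constant depends on $k$. By the choice of $R$ there are $s$ and $g$ with $|s-t|+|g|\leq C_0\rho$ and $\dist(R(\widetilde x),g\sigma(s,0)g^{-1})\leq C_0\rho^2$. As $\Ad(g)V(s)=V(t)+O(\rho)$, Taylor's formula gives
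$$
g\sigma(s,kQ)g^{-1}=\exp\big(kQV(t)+O_k(\rho^3)\big)\,g\sigma(s,0)g^{-1}.
$$
Comparing the last two formulas, we obtain
$$
\dist\big(g^{-1}u(\widetilde x)g,\ \sigma(s,kQ)\big)\leq C_0\rho^2+O_k(\rho^3).
$$
The constants $C_0$, $c_2$ and $\epsilon$ do not depend on $k$. Fix $k$ with $\epsilon kc_2>C_0$. For small $\rho$ the right-hand side is then at most $\epsilon kQ$. By \eqref{cone} with $\tau=kQ$, and by the invariance of $S$, we get $\Ball(W(\widetilde x),c_1(kc_2)^m\rho^{2m})\subset S$. Since $|z|\leq\rho$, assertion (b) holds with $\mu:=2m+1$.
\end{proof}

\section{Neighborhoods of the identity as word images}\label{s7}

To apply Theorem \ref{local} we must join the set $\Kk$ of Proposition \ref{fold} to the trivial tuple while the values of the word stay in $S$. We steer the values with a factor that is negligible near $z=1$.

\begin{lem}\label{steer}
Let $z_0\in G\setminus Z$, let $\mu\geq1$ and let $h_1,\ldots,h_l$ be loops in $G$ based at $1$. There are a word $\kappa(z,a,b)$, where $a$ and $b$ are tuples of letters, a value $a_0$ of $a$, and loops $b_1,\ldots,b_l$ based at the trivial tuple such that:
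\begin{itemize}
\item[(a)] $\kappa(z,a,1)=1$, and $|\kappa(z,a,b)|=O(|z|^{\mu+1})$ uniformly in $a$ and $b$;
\item[(b)] $\kappa(z_0,a_0,b_i(s))=h_i(s)$ for all $i$ and $s$.
\end{itemize}
\end{lem}
\begin{proof}
For $\alpha\in G^{\mu+1}$ let $\omega(z,\alpha)$ be the iterated commutator of the $\mu+1$ elements $\alpha_jz\alpha_j^{-1}$. By \eqref{bch} we have $|\omega|=O(|z|^{\mu+1})$. The conjugates of $z_0$ generate a dense subgroup of the centerless group $G/Z$. So each non-central element has a non-central commutator with one of them. By induction $\omega(z_0,\alpha)\notin Z$ for some $\alpha$. By \eqref{fix} there is $a_0=(\alpha^1_0,\ldots,\alpha^N_0)$ such that the elements $\omega_j:=\omega(z_0,\alpha_0^j)$ have no common non-zero fixed vector.

For $a=(\alpha^1,\ldots,\alpha^N)$ and $\beta\in G^N$ put $\kappa_0(z,a,\beta):=\prod_{j=1}^N[\beta_j,\omega(z,\alpha^j)]$. The derivative of $\beta\mapsto\kappa_0(z_0,a_0,\beta)$ at the trivial tuple is $Y\mapsto\sum_j(\id-\Ad\omega_j)Y_j$. It is onto, because the orthogonal complement of its image is the common fixed space of the $\omega_j$. Hence this map has a continuous section near $1$ that sends $1$ to the trivial tuple.

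As $G$ is simply connected, each $h_i$ is null-homotopic. Subdividing the homotopies, we write each $h_i$ as a pointwise product of $L$ based loops in the domain of the section, with the same $L$ for all $i$. Let $\kappa$ be the product of $L$ copies of $\kappa_0$, each with its own letters $\beta$, and lift each factor of $h_i$ by the section.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
If the Weyl group contains $-1$, implication (i) $\Longrightarrow$ (ii) follows from Lemma \ref{easy} and Proposition \ref{conn}.

Now let $G$ be of any type and assume (ii). The set $U:=\Int S$ is connected, because it contains a dense connected subset. It contains $1$ and its closure is $S$. Let $W$, $\Kk$ and $\mu$ be given by Proposition \ref{fold}. Pick points $x_1,\ldots,x_l$, one in each connected component of $\Kk$.

\step{1}{The corrected word.} Let $z(s)$, for $0\leq s\leq1$, be a short geodesic from $1$ to a non-central element $z_0$. If it is short enough, then $W(1,z(s))\in U$ for all $s$, and by Proposition \ref{fold}(b) also $W(x_i,z(s))\in U$ for $s>0$. Choose a path $x_i(s)$ in $G^D$ from the trivial tuple to $x_i$. Choose a path $\gamma_i$ in $U$ from $W(1,z_0)$ to $W(x_i,z_0)$. Then
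$$
h_i(s):=\gamma_i(s)\,W(x_i(s),z_0)^{-1}
$$
is a loop based at $1$. Apply Lemma \ref{steer} and put
$$
W'(x,z,a,b):=\kappa(z,a,b)\,W(x,z),\qquad\Kk':=\Kk\times\{(1,a_0,1)\}.
$$
We have $W'(\Kk')=S$. Let $O'$ be the interior of $W'^{-1}(S)$. It contains $W'^{-1}(U)$. It also contains $\Kk'$, by Proposition \ref{fold}(b) and because $|\kappa|\leq|z|^\mu$ for $z$ near $1$.

\step{2}{The set $\Kk'$ lies in the connected component $O$ of $O'$ that contains the trivial tuple.} We join the trivial tuple to $(x_i,1,a_0,1)$ by four paths.
\begin{itemize}
\item Move $a$ from $1$ to $a_0$. The value of $W'$ stays equal to $1$.
\item Follow $(1,z(s),a_0,1)$. The value is $W(1,z(s))\in U$.
\item Follow $(x_i(s),z_0,a_0,b_i(s))$. The value is $\gamma_i(s)\in U$.
\item Follow $(x_i,z(1-s),a_0,1)$. The value lies in $U$ for $s<1$, and the end point lies in $\Kk'$.
\end{itemize}
All four paths lie in $O'$. So each connected component of $\Kk'$ is contained in $O$.

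\step{3}{Conclusion.} Let $u$ be given by Theorem \ref{local} for $O$ and $\Kk'$, and put $w:=W'\circ u$. As $S$ is $\Aut(G)$-invariant,
$$
S=W'(\Kk')\subset w(G)\subset\bigcup_{\alpha\in\Aut(G)}\alpha(W'(O))\subset S.
$$
The word $w$ is non-trivial because $S\neq\{1\}$.\qed

\section{Two consequences of Theorem \ref{main}}\label{s8}

\subsection{Proof of Corollary \ref{su2}}
The Weyl group of $\SU(2)$ contains $-1$, all its automorphisms are inner, and the trace identifies its space of conjugacy classes with $[-2,2]$. So the invariant closures of connected open neighborhoods of $1$ are the sets $\{\tr\geq a\}$ with $a\in[-2,2)$. Such a set is $\Q$-semialgebraic if and only if the interval $[a,2]$ is, that is, if and only if $a$ is algebraic.\qed

\subsection{Proof of Corollary \ref{sun}}
Write $a=2\sin(\theta/2)$ with $0<\theta<2\pi/n$, and let $S$ be the ball in the statement. The eigenvalues of an element of $S$ have arguments in $[-\theta,\theta]$. The sum of these arguments is a multiple of $2\pi$ of absolute value less than $2\pi$, so it is zero. Hence $S$ is the exponential of the convex body $\{X\in\mathfrak{su}(n):\|X\|\leq\theta\}$. The exponential of the interior of this body is the open set $\{\|g-1\|<a\}$, which is therefore connected and dense in $S$.

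The set $S$ is invariant under inner automorphisms and under complex conjugation, so it is $\Aut(\SU(n))$-invariant. By Theorem \ref{main} and Lemma \ref{easy} it is a word image if and only if it is $\Q$-semialgebraic. As $a$ is the maximum of $\|g-1\|$ on $S$, this happens exactly when $a$ is algebraic.\qed

\end{document}
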